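\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corl}[thm]{Corollary}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\conj}{\operatorname{conj}}
\newcommand{\ov}{\overline}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Property $R_\infty$ for Artin, Coxeter and residually finite groups]{Property $R_\infty$ for nonabelian Artin groups and infinite Coxeter groups, and the Fel'shtyn--Troitsky conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an Artin group has property $R_\infty$ if and only if it is nonabelian, and that a Coxeter group has it if and only if it is infinite. The main step is to show that a finitely generated group without property $R_\infty$ has virtually prosolvable profinite completion. This confirms the Fel'shtyn--Troitsky conjecture for linear groups over arbitrary fields. We also show that the conjecture is false in general, even for nonamenable groups: a countable group embeds in a finitely generated residually finite group without property $R_\infty$ if and only if it is virtually residually finite solvable.

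\smallskip\noindent
{\bf 2020 Mathematics Subject Classification~}
Primary: 20E45, 20F36, 20F55; Secondary: 20E22, 20E26, 20E36.

\smallskip\noindent
{\bf Keywords\ \ }
Artin groups, Coxeter groups, linear groups, residually finite groups, property $R_\infty$, twisted conjugacy.
\end{abstract}

\maketitle

\section{Introduction}

An automorphism $\varphi$ of a group $G$ determines an action of $G$ on itself, given by $x\cdot g=xg\varphi(x)^{-1}$. Its orbits are the \emph{$\varphi$-twisted conjugacy classes}, and their number $R(\varphi)$ is the \emph{Reidemeister number} of $\varphi$. If no automorphism of $G$ has finite Reidemeister number, then $G$ is said to have \emph{property $R_\infty$}.

This property, which comes from fixed point theory, is known for non-elementary hyperbolic groups~\cite{LL,Fel}, for many lattices~\cite{MS}, and for groups with suitable invariant quasimorphisms~\cite{FFW}, among others. Fel'shtyn and Troitsky~\cite{FT15} conjectured that \emph{a finitely generated residually finite group either has property $R_\infty$ or is virtually solvable}. A weaker form of the conjecture predicts property $R_\infty$ for all nonamenable finitely generated residually finite groups. The weaker form was announced as a theorem in the preprint~\cite{FT12}, but both forms are listed as conjectures in the recent literature~\cite{SV26}. Troitsky~\cite{Tro24} proved the corresponding dichotomy for residually finite groups of finite upper rank.

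Let $\Gamma$ be a Coxeter graph on a finite set $S$, with labels $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for $s\ne t$. The \emph{Artin group} $A[\Gamma]$ is generated by $S$, with one relation $sts\cdots=tst\cdots$, having $m_{st}$ letters on each side, for each finite label. Adding the relations $s^2=1$ gives the \emph{Coxeter group} $W[\Gamma]$. The kernel of $A[\Gamma]\to W[\Gamma]$ is the \emph{pure Artin group}, and $\Gamma$ is \emph{spherical} if $W[\Gamma]$ is finite.

Previous results on property $R_\infty$ for these groups include the following cases:
\begin{itemize}
\item braid groups~\cite{FG} and pure braid groups~\cite{DGO};
\item Artin groups of types $A_n$, $B_n$, $D_4$, $I_2(m)$ and their pure subgroups, and Artin groups of types $\widetilde A_n$, $\widetilde C_n$~\cite{CS};
\item Artin groups of type $D_n$ and several classes of large hyperbolic type~\cite{SV24};
\item nonabelian right-angled Artin groups~\cite{Wit};
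\item large-type free-of-infinity Artin groups, and infinite Coxeter groups whose infinite components are strongly rigid, including the virtually abelian ones~\cite{Sor}.
\end{itemize}
A fuller list, including the Coxeter groups covered by general theorems on negative curvature, can be found in~\cite{Sor}. The last item is deduced from Soroko's theorem~\cite[Theorem~1]{Sor} that $R(\varphi)=\infty$ whenever $\Gamma$ is nonspherical and $\varphi$ is an automorphism of $A[\Gamma]$ or $W[\Gamma]$ with $\varphi(S)\subseteq S\cup S^{-1}$.

Our first result removes the hypothesis on $\varphi$ and also settles all spherical types.

\begin{thm}\label{thm:main}
An Artin group has property $R_\infty$ if and only if it is nonabelian. A Coxeter group has property $R_\infty$ if and only if it is infinite. Moreover, property $R_\infty$ holds for every group commensurable with a nonabelian Artin group or with a Coxeter group that is not virtually abelian.
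\end{thm}

The last assertion applies, for instance, to all nonabelian pure Artin groups of spherical type. The proof does not require a description of the automorphism groups. It rests on the following restriction on finite quotients, which we derive from a theorem of Guralnick and Navarro~\cite{GN}, and hence from the classification of finite simple groups.

\begin{thm}\label{thm:prosolvable}
Let $G$ be a finitely generated group with an automorphism $\varphi$ such that $R(\varphi)<\infty$. Then $G$ has a characteristic subgroup $N$ of finite index whose image in every finite quotient of $G$ is solvable. If $R(\varphi)=1$, one can take $N=G$.
\end{thm}

\begin{corl}\label{cor:linear}
Let $G$ be a finitely generated group. If some finite index subgroup of $G$ has a finite-dimensional representation, over any field, whose image is not virtually solvable, then $G$ has property $R_\infty$. In particular, the Fel'shtyn--Troitsky conjecture holds for linear groups.
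\end{corl}

For general residually finite groups, Theorem~\ref{thm:prosolvable} turns out to be the only restriction on subgroups. We call a group \emph{residually finite solvable} if it embeds in a Cartesian product of finite solvable groups.

\begin{thm}\label{thm:embedding}
Let $\Delta$ be a countable group.
\begin{enumerate}
\item $\Delta$ embeds in a finitely generated residually finite group having an automorphism $\varphi$ with $R(\varphi)=1$ if and only if $\Delta$ is residually finite solvable.
\item $\Delta$ embeds in a finitely generated residually finite group without property $R_\infty$ if and only if $\Delta$ is virtually residually finite solvable.
\end{enumerate}
\end{thm}

Free groups are residually finite $2$-groups, so part (1) has the following immediate consequence.

\begin{corl}\label{cor:counterexample}
There is a finitely generated residually finite group which contains a nonabelian free subgroup and has an automorphism with a single twisted conjugacy class. Thus both forms of the Fel'shtyn--Troitsky conjecture are false.
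\end{corl}

The construction is elementary and does not use the classification. It follows the tradition of the wreath product embeddings of B.\,H.~Neumann and H.~Neumann~\cite{NN} and Wilson~\cite{Wil}. Finite order automorphisms of a lattice were used earlier to obtain finite Reidemeister numbers in lamplighter-type groups; see~\cite{GW,Tro23}.

\section{Preliminaries}

We write $[x,y]=xyx^{-1}y^{-1}$. If $A$ and $B$ are abelian subgroups of a group, then $[A,B]$ is the derived subgroup of $\langle A,B\rangle$. A subgroup $H$ is \emph{invariant} under an automorphism $\psi$ if $\psi(H)=H$. We use the same letter for the automorphisms induced on invariant subgroups and their quotients, and write $R(\psi,H)$ to specify the group. An automorphism is \emph{fixed-point-free} if it fixes only the identity. Note that $R(\psi,G)=1$ exactly when the map $x\mapsto x\psi(x)^{-1}$ is onto.

The next two lemmas collect standard facts.

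\begin{lem}\label{lem:basic}
Let $\psi\in\Aut(G)$ and let $H\le G$ be invariant.
\begin{enumerate}
\item If $H$ is normal, then $G\to G/H$ induces a surjection on twisted conjugacy classes.
\item If $H$ has finite index, then $R(\psi,H)\le[G:H]\,R(\psi,G)$.
\item $R(\conj_g\circ\psi)=R(\psi)$ for all $g\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. For (2), each $G$-orbit splits into at most $[G:H]$ orbits of $H$. For (3), right multiplication by $g$ maps the classes of $\conj_g\circ\psi$ onto those of $\psi$.
\end{proof}

\begin{lem}\label{lem:one}
Let $\psi\in\Aut(G)$. Each of the following conditions implies $R(\psi,G)=1$.
\begin{enumerate}
\item $G$ is a union of finite invariant subgroups, and $\psi$ is fixed-point-free.
\item $G$ has an invariant normal subgroup $N$ with $R(\psi,N)=R(\psi,G/N)=1$.
\item $G$ is a restricted direct product $\bigoplus_v K_v$ whose factors are permuted by $\psi$, the orbit of each $K_v$ has finite length $d_v$, and $R(\psi^{d_v},K_v)=1$ for all $v$.
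\end{enumerate}
\end{lem}

\begin{proof}
In (1), the map $x\mapsto x\psi(x)^{-1}$ is injective, hence bijective, on each finite invariant subgroup. In (2), every element is twisted conjugate to an element of $N$, and then to $1$.

In (3) we may assume that there is a single orbit $K,\psi(K),\dots,\psi^{d-1}(K)$. Twisted conjugation by an element of $\psi^i(K)$ can clear the $i$-th coordinate while changing only the next one. Doing this for $i=1,\dots,d-1$ brings any element to some $g\in K$. Write $g=x\psi^d(x)^{-1}$ with $x\in K$. Then $g=y\psi(y)^{-1}$ for $y=x\psi(x)\cdots\psi^{d-1}(x)$.
\end{proof}

All wreath products $L\wr E$ are restricted, and we regard the elements of the base group as functions $E\to L$. Automorphisms $\alpha$ of $L$ and $\gamma$ of $E$ \emph{induce} an automorphism of $L\wr E$, which acts as $\gamma$ on $E$ and as $f\mapsto\alpha\circ f\circ\gamma^{-1}$ on the base group.

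\begin{lem}\label{lem:wreath}
If $\gamma^d=\id$, and both $\gamma$ and $\alpha^d$ are fixed-point-free, then the induced automorphism of $L\wr E$ is fixed-point-free.
\end{lem}

\begin{proof}
A fixed element lies in the base group, and all its values are fixed by $\alpha^d$.
\end{proof}

We use the Kaloujnine--Krasner theorem that a group $G$ with a finite index normal subgroup $N$ embeds in $N\wr(G/N)$. We also use two classical results on linear groups; see~\cite[Chapters~3 and~4]{Weh}. By Malcev's theorem, a finitely generated subgroup of $\GL_n(k)$, where $k$ is a field, embeds in a Cartesian product of groups $\GL_n(k_i)$ over finite fields $k_i$. By Zassenhaus's theorem, the derived length of a solvable subgroup of $\GL_n(k)$ is bounded in terms of $n$ alone.

The last result we need extends the solvability of finite groups with a fixed-point-free automorphism~\cite{Row}.

\begin{thm}[{Guralnick--Navarro~\cite[Theorem~B]{GN}}]\label{thm:GN}
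Let $N$ be a normal subgroup of a finite group $F$, and let $t\in F$. If all elements of the coset $Nt$ are conjugate in $F$, then $N$ is solvable.
\end{thm}

\section{Proofs of property \texorpdfstring{$R_\infty$}{R-infinity}}

\begin{proof}[Proof of Theorem~\ref{thm:prosolvable}]
By Lemma~\ref{lem:basic}(1), we have $R(\varphi,G/N)\le R(\varphi)$ for every characteristic subgroup $N$ of finite index. Choose $N$ for which $R(\varphi,G/N)$ is maximal. If $R(\varphi)=1$, choose $N=G$.

Let $M\le N$ be another characteristic finite index subgroup of $G$. By maximality, the surjection from the twisted conjugacy classes of $G/M$ to those of $G/N$ is a bijection. Hence every $g\in N/M$ has the form $x\varphi(x)^{-1}$ with $x\in G/M$. Let $t$ be the automorphism of $G/M$ induced by $\varphi$. In the finite group $(G/M)\rtimes\langle t\rangle$ we then have $gt=xtx^{-1}$. Thus the coset $(N/M)t$ lies in one conjugacy class, and $N/M$ is solvable by Theorem~\ref{thm:GN}. Since $G$ is finitely generated, every finite index subgroup of $G$ contains such a subgroup $M$, and the result follows.
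\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Suppose that $G$ does not have property $R_\infty$, and let $N$ be given by Theorem~\ref{thm:prosolvable}. Let $\rho\colon G_1\to\GL_n(k)$ be a representation of a finite index subgroup, and put $H=N\cap G_1$. Every finite index subgroup of $H$ contains a finite index normal subgroup of $G$, so every finite quotient of $H$ is solvable. By Malcev's theorem, the finitely generated group $\rho(H)$ therefore embeds in a product of solvable linear groups of degree $n$. By Zassenhaus's theorem it is solvable. Hence $\rho(G_1)$ is virtually solvable.
\end{proof}

For Artin groups we use a specialization of the generalized Burau representation; compare~\cite{Squ}. We include the verification for completeness.

\begin{lem}\label{lem:burau}
If $m_{st}\ne2$ for some $s\ne t$, then $A[\Gamma]$ has a finite-dimensional real representation whose image contains a nonabelian free group.
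\end{lem}

\begin{proof}
Equip $V=\bigoplus_{s\in S}\R e_s$ with the symmetric bilinear form given by $(e_s,e_s)=5$ and $(e_s,e_t)=-4\cos(\pi/m_{st})$ for $s\ne t$, where $\pi/\infty=0$. Put $\sigma_s(v)=v-(e_s,v)e_s$.

Fix $s\ne t$, and write $m=m_{st}$ and $b=4\cos(\pi/m)$. The form is positive definite on the plane $P=\R e_s\oplus\R e_t$, so $V=P\oplus P^\perp$. Both $\sigma_s$ and $\sigma_t$ are trivial on $P^\perp$, and on $P$ they are given by
\[
\sigma_s=\begin{pmatrix}-4&b\\0&1\end{pmatrix},\qquad
\sigma_t=\begin{pmatrix}1&0\\b&-4\end{pmatrix}.
\]
We work on $P$ from now on. For $m<\infty$, the matrix $C=\sigma_s\sigma_t/4$ is diagonalizable over $\mathbb C$, with eigenvalues $e^{\pm2\pi i/m}$. If $m=2k$, then $C^k=-1$, whence $(\sigma_s\sigma_t)^k=(\sigma_t\sigma_s)^k$. If $m=2k+1$, consider $a_j=\tr(C^j\sigma_s)$. We have $a_{-1}=3$, $a_0=-3$ and $a_{j+1}+a_{j-1}=2\cos(2\pi/m)a_j$. So $a_j$ is proportional to $\sin((2j+1)\pi/m)$, and $a_k=0$. Since $\det(C^k\sigma_s)=-4$, we get $(C^k\sigma_s)^2=4$, and therefore
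\[
C^k\sigma_s=4\sigma_s^{-1}C^{-k}=4\sigma_s^{-1}C^{k+1}=\sigma_tC^k.
\]
Thus $s\mapsto\sigma_s$ defines a representation of $A[\Gamma]$.

If $3\le m\le\infty$, then $e_s$ and $e_t$ are neither parallel nor orthogonal. The four eigenlines $\R e_s$, $e_s^\perp$, $\R e_t$, $e_t^\perp$ in $P$ are then distinct. Both matrices have eigenvalues $-4$ and $1$, so by ping-pong on the projective line their sufficiently high powers generate a free group of rank~$2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If all labels equal $2$, then $A[\Gamma]=\Z^{|S|}$ and $R(-\id)=2^{|S|}$. Otherwise $A[\Gamma]$ is nonabelian, and Lemma~\ref{lem:burau} and Corollary~\ref{cor:linear} give property $R_\infty$ for $A[\Gamma]$ and for every group commensurable with it.

A finite group does not have property $R_\infty$, so let $W$ be an infinite Coxeter group. Since $W$ is linear, Corollary~\ref{cor:linear} applies to $W$ and to all groups commensurable with it, unless $W$ is virtually solvable. In that case $W$ is a direct product of finite and affine Coxeter groups~\cite[Section~17.2]{Dav}, hence virtually abelian, and property $R_\infty$ is~\cite[Corollary~4(2)]{Sor}. We also give a direct argument.

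Write $W=W_f\times(\Lambda\rtimes W_0)$, where $W_f$ is finite, $\Lambda\ne0$ is a lattice in a Euclidean space $V$, and $W_0$ is a finite reflection group with no nonzero fixed vector. The factor $W_f$ is the largest finite normal subgroup, so by Lemma~\ref{lem:basic}(1) we may assume that it is trivial. Then $\Lambda$ consists of the elements with finite conjugacy class, so any $\varphi\in\Aut(W)$ restricts to some $\sigma\in\GL(\Lambda)$ normalizing $W_0$. In particular, $\sigma$ permutes the reflections and the chambers of $W_0$. By Lemma~\ref{lem:basic}(3) we may assume that it preserves an open chamber. It also permutes the primitive vectors of $\Lambda$ that are negated by a reflection. These form a finite spanning set of $V$, so $\sigma$ has finite order. Summing an orbit in the invariant chamber gives a nonzero fixed vector. Hence $R(\varphi,\Lambda)=|\Lambda/(1-\sigma)\Lambda|=\infty$, and $R(\varphi)=\infty$ by Lemma~\ref{lem:basic}(2).
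\end{proof}

\section{Residually finite groups without property \texorpdfstring{$R_\infty$}{R-infinity}}\label{sec:embedding}

In a Cartesian product of finite groups with fixed-point-free automorphisms, every equation $x\varphi(x)^{-1}=g$ has a solution. The difficulty in Theorem~\ref{thm:embedding} is to keep these solutions inside a finitely generated subgroup. We first express them through invariant abelian subgroups, then reduce the number of these subgroups to two, and finally encode each of the two by a single function on a lattice.

\subsection{Triangular groups}
A \emph{tower} is a finite sequence $X=(X_1,\dots,X_r)$ of finite abelian groups, equipped with fixed-point-free automorphisms $\alpha_i$ whose orders are pairwise coprime and coprime to $30$. We also write $X$ for $X_1\times\dots\times X_r$. A map $h\colon X\to X$ is \emph{strictly triangular} if, for each $i$, the coordinate $h(x)_i$ depends only on $x_1,\dots,x_{i-1}$. The maps $x\mapsto x+h(x)$, with $h$ strictly triangular, form a permutation group
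\[
T(X)\cong T(X_2,\dots,X_r)\wr X_1.
\]
Let $\alpha$ be the automorphism of $T(X)$ given by conjugation by $\alpha_1\times\dots\times\alpha_r$.

\begin{lem}\label{lem:tower}
For every tower $X$ and every divisor $k$ of $30$, the automorphism $\alpha^k$ of $T(X)$ is fixed-point-free. Every finite solvable group embeds in $T(X)$ for some tower $X$.
\end{lem}

\begin{proof}
By the assumption on the orders, the permutation of $X$ acting as $\alpha_i$ on $X_i$ and trivially on the other factors is a power of $(\alpha_1\times\dots\times\alpha_r)^k$. If $\id+h$ commutes with it, then $\alpha_i(h(x)_i)=h(x)_i$, so $h(x)_i=0$ for all $x$. This proves the first assertion.

Let $C$ be a finite abelian group, let $\ell$ be a prime not dividing $|C|$, and let $\zeta_\ell$ be a primitive $\ell$-th root of unity. The group $C\otimes\Z[\zeta_\ell]$ contains $C$, and multiplication by $\zeta_\ell$ is fixed-point-free on it, because $1-\zeta_\ell$ divides $\ell$. Apply this, with distinct large primes, to the factors of the derived series of a finite solvable group $F$. This gives a tower $X$, and $F$ embeds in $T(X)$ by the Kaloujnine--Krasner theorem and induction.
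\end{proof}

The point of the next lemma is that the number of abelian subgroups does not depend on $X$. It is in the spirit of Ab\'ert's factorization of symmetric groups~\cite{Abe}, and its proof uses Bennett's device~\cite{Ben} of computing a value in an auxiliary register and then erasing it.

\begin{lem}\label{lem:four}
For every tower $X$ there are a tower $Y$, an $\alpha$-equivariant embedding $T(X)\le T(Y)$, and invariant abelian subgroups $U_1,U_2,U_3,U_4\le T(Y)$ such that every element of $T(X)$ is a commutator of two elements of $U_1U_2U_3U_4$.
\end{lem}

\begin{proof}
Put $e=|T(X)|$ and $X_0=(\Z/e\Z)\otimes\Z[\zeta_\ell]$, with $\ell$ a large prime, so that $X^+=(X_0,X_1,\dots,X_r)$ is a tower. The embedding $g\mapsto\id\times g$ of $T(X)$ in $T(X^+)$ is equivariant. Choose $c\in X_0$ and a homomorphism $\nu\colon X_0\to\Z/e\Z$ with $\nu(c)=1$. Then $\id\times g=[a,b]$, where
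\[
a(x_0,x)=(x_0,g^{\nu(x_0)}(x)),\qquad b(x_0,x)=(x_0+c,x).
\]
Renaming $X^+$ as $X$, it therefore suffices to find an equivariant embedding of $T(X)$ in some $T(Y)$ whose image lies in a product of four invariant abelian subgroups.

Let $Y_i=X_i\times X_i$, with automorphism $\alpha_i\times\alpha_i$, and write the points of $Y$ as pairs $(x,y)\in X\times X$. For $g\in T(X)$ define $\widetilde g\in T(Y)$ by $\widetilde g(x,y)=(x',y)$, where
\[
x'_i=\begin{cases}g(x)_i&\text{if }y_1=\dots=y_{i-1}=0,\\ x_i&\text{otherwise.}\end{cases}
\]
For fixed $y$, this is the action of $T(X)$ on an initial segment of the coordinates of $x$, and for $y=0$ it is the action on all of them. Thus $g\mapsto\widetilde g$ is an injective homomorphism, and it is clearly equivariant.

As $h$ ranges over the strictly triangular maps of $X$, the permutations
\[
(x,y)\mapsto(x,\,y+h(x))\qquad\text{and}\qquad(x,y)\mapsto(x+h(x+y),\,y-h(x+y))
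\]
form invariant abelian subgroups $V_1(Y)$ and $V_2(Y)$ of $T(Y)$, respectively. Given $g$, let $u_1\in V_1(Y)$ correspond to $h=g-\id$, let $u_2\in V_2(Y)$ correspond to $h=\id-g^{-1}$, and put $s=u_2u_1$. Then
\[
s(x,0)=u_2(x,g(x)-x)=(g(x),0)=\widetilde g(x,0).
\]

It remains to correct $s$ outside $X\times\{0\}$. For a prefix $v\in Y_1\times\dots\times Y_d$ and $u\in T(Y)$, write $u(v,z)=(u(v),u_v(z))$, where $z\in Y_{>d}=Y_{d+1}\times\dots\times Y_r$. The formulas above show that $u\in V_k(Y)$ implies $u_v\in V_k(Y_{>d})$. Call $v$ an \emph{exit} if its $y$-coordinates satisfy $y_1=\dots=y_{d-1}=0$ and $y_d\ne0$. Every point outside $X\times\{0\}$ has exactly one exit as a prefix.

For $k=1,2$, let $V_k^*$ consist of the permutations which fix $X\times\{0\}$ pointwise and which, for every exit $v$, of length $d$ say, have the form $(v,z)\mapsto(v,w_v(z))$ with $w_v\in V_k(Y_{>d})$. This is an abelian subgroup of $T(Y)$. It is invariant, since the automorphisms of the $Y_i$ permute the exits of each length.

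As $s$ and $\widetilde g$ agree on $X\times\{0\}$, they add the same element to the $i$-th coordinate whenever $y_1=\dots=y_{i-1}=0$. So $s(v)=\widetilde g(v)$ for every exit $v$. Also $\widetilde g_v=\id$, and hence
\[
\widetilde g^{\,-1}s(v,z)=(v,s_v(z)),\qquad s_v=(u_2)_{u_1(v)}\,(u_1)_v\in V_2(Y_{>d})\,V_1(Y_{>d}).
\]
Therefore $\widetilde g^{\,-1}s\in V_2^*V_1^*$, and $\widetilde g\in V_2(Y)\,V_1(Y)\,V_1^*\,V_2^*$.
\end{proof}

\subsection{Reduction to two abelian subgroups}
For a sequence of groups $(L_n)_{n\ge1}$, put
\[
L_\infty=\prod_nL_n\Big/\bigoplus_nL_n,
\]
and denote images in this quotient by a bar. Automorphisms of the $L_n$ act on $L_\infty$ coordinatewise, and subgroups $A_n\le L_n$ give a subgroup $A_\infty\le L_\infty$.

\begin{lem}\label{lem:two}
Let $\Delta$ be countable and residually finite solvable. There are finite groups $L_n$, each with an automorphism $\alpha$ and invariant abelian subgroups $A_n,B_n$, and countable invariant subgroups $A\le A_\infty$ and $B\le B_\infty$, such that, with $K=[A,B]$:
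\begin{enumerate}
\item $\alpha^6$ is fixed-point-free on every $L_n$;
\item $R(\alpha^6,A)=R(\alpha^6,B)=1$;
\item $R(\alpha,K)=R(\alpha^6,K)=1$;
\item there is an embedding $\Delta\le\prod_n[A_n,B_n]$ with $\ov\Delta\le K$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:tower} we may assume that $\Delta\le\prod_nT_{n,0}$, where each $T_{n,0}$ is the triangular group of a tower. Applying Lemma~\ref{lem:four} repeatedly, we obtain equivariant embeddings
\[
T_{n,0}\le T_{n,1}\le\dots\le T_{n,n}=:T_n
\]
and, for $0\le i<n$, invariant abelian subgroups $U_{n,4i+1},\dots,U_{n,4i+4}\le T_{n,i+1}$ such that every element of $T_{n,i}$ is a commutator of two elements of their product.

Let $\mathcal T_i$ and $\mathcal U_j$ be the subgroups of $T_\infty$ represented by the sequences whose $n$-th term lies in $T_{n,i}$, respectively in $U_{n,j}$, for all large $n$. Put $\mathcal T=\bigcup_i\mathcal T_i$. Every element of $\mathcal T_i$ is a commutator of two elements of $\mathcal U_{4i+1}\cdots\mathcal U_{4i+4}\subseteq\mathcal T_{i+1}$. Hence $\mathcal T$ is perfect and is generated by the $\mathcal U_j$. Lemmas~\ref{lem:tower} and~\ref{lem:one}(1), applied in each coordinate, give
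\begin{equation}\label{eq:thirty}
R(\alpha^k,\mathcal T)=R(\alpha^k,\mathcal U_j)=1\qquad\text{for all }j\text{ and all }k\mid30.
\end{equation}

Let $B$ be a vector space over $\mathbb F_{11}$ with basis $e_1,e_2,\dots$, and let $B_n$ be the span of $e_1,\dots,e_{4n}$. We identify $B$ with the subgroup of $B_\infty$ represented by the eventually constant sequences. Let $\alpha$ act on $B$ as multiplication by $3$, which has order $5$. Put $L_n=T_n\wr B_n$, with the induced automorphism $\alpha$. Lemma~\ref{lem:wreath}, applied to the sixth powers with $d=5$, gives~(1). Let $A_n$ consist of the functions $B_n\to T_n$ which take values in $U_{n,j}$ on the $\alpha$-orbit of $e_j$, for $1\le j\le4n$, and are trivial elsewhere. This is an invariant abelian subgroup of $L_n$.

Identify $T_n$ with the group of functions supported at $0\in B_n$. Then $\langle A_n,B_n\rangle$ contains $U_{n,1},\dots,U_{n,4}$, so $T_{n,0}\le[A_n,B_n]$. Thus $\Delta\le\prod_n[A_n,B_n]$.

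Every finite subset of $B$ lies in $B_n$ for large $n$, so $\mathcal T\wr B$ is naturally an invariant subgroup of $L_\infty$. Let $\mathcal A\le A_\infty$ consist of the finitely supported functions $B\to\mathcal T$ which take values in $\mathcal U_j$ on the orbit of $e_j$, for all $j$, and are trivial elsewhere. Then $\langle\mathcal A,B\rangle=\mathcal T\wr B$. Since $\mathcal T$ is perfect,
\[
[\mathcal A,B]=\bigoplus_B\mathcal T\ \ge\ \ov\Delta.
\]
The orbits of $\alpha$ and $\alpha^6$ on $B$ have length $1$ or $5$. Hence \eqref{eq:thirty} and Lemma~\ref{lem:one}(3) give
\[
R(\alpha^6,\mathcal A)=R(\alpha,[\mathcal A,B])=R(\alpha^6,[\mathcal A,B])=1.
\]
Also $R(\alpha^6,B)=1$, as $3^6\ne1$ in $\mathbb F_{11}$.

Finally, we replace $\mathcal A$ by a countable subgroup. Each element of $[\mathcal A,B]$ lies in $[A',B]$ for some finitely generated $A'\le\mathcal A$. We can therefore choose countable subgroups $A^{(0)}\le A^{(1)}\le\dots$ of $\mathcal A$ such that $\ov\Delta\le[A^{(0)},B]$ and, for every $i$:
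\begin{itemize}
\item $A^{(i+1)}$ contains $\alpha^{\pm1}(A^{(i)})$ and a solution $x$ of $x\alpha^6(x)^{-1}=a$ for each $a\in A^{(i)}$;
\item $[A^{(i+1)},B]$ contains a solution $x$ of $x\alpha^k(x)^{-1}=g$ for each $g\in[A^{(i)},B]$ and $k\in\{1,6\}$.
\end{itemize}
Then $A=\bigcup_iA^{(i)}$ satisfies (2)--(4).
\end{proof}

\subsection{The finitely generated group}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
If the group $G$ in Theorem~\ref{thm:prosolvable} is residually finite, then the subgroup $N$ is residually finite solvable. This proves the necessity of the conditions in (1) and (2).

Suppose now that $\Delta$ is residually finite solvable, and take the groups provided by Lemma~\ref{lem:two}. We prove (1) in four steps and deduce (2) in a fifth. Abelian groups are written additively.

\smallskip\noindent\emph{Step 1: the construction.}
Put $\beta=\alpha^6$. By Lemma~\ref{lem:two}(1), $\beta-1$ is invertible on $A_n$ and on $B_n$. So $\theta=\beta+\beta^{-1}(\beta-1)^{-1}$ is an endomorphism of these groups, and
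\begin{equation}\label{eq:theta}
(\theta-\beta)\beta(\beta-1)=1.
\end{equation}
By Lemma~\ref{lem:two}(2), the induced endomorphisms of $A_\infty$ and $B_\infty$ map $A$ and $B$ into themselves. Define polynomials $p_k\in\Z[z]$, for $k\in\Z$, by $p_0=1$, $p_1=0$ and $p_{k+1}+p_{k-1}=zp_k$. The map $(a,a')\mapsto(a',\theta a'-a)$ permutes each of the finite sets $A_n^2$ and $B_n^2$. Hence the sequence $(p_k(\theta))_{k\in\Z}$ is periodic on both $A_n$ and $B_n$, with a common period $d_n$.

Choose finite sets $J_n\subset\Z$ and positive integers $m_n$ inductively. Let $J_n$ be a set of $|L_n|$ negative multiples of $m_1\cdots m_{n-1}$, disjoint from $J_1,\dots,J_{n-1}$. Then let $m_n$ be a multiple of $d_n$ such that the elements of $\{-n,\dots,n\}\cup J_1\cup\dots\cup J_n$ are distinct modulo $m_n$.

List the elements of $A$ as $a_1,a_2,\dots$, allowing repetitions, and choose representatives $(a_{j,n})_n\in\prod_nA_n$. Let $c_n\colon\Z/m_n\Z\to A_n$ be a function which sends $j$ to $a_{j,n}$ for $1\le j\le n$, maps $J_n$ onto $A_n$, and vanishes on all other residues. For $j\in\Z$ put $c(j)=(c_n(j))_n\in\prod_nA_n$. Our choices ensure that:
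\begin{itemize}
\item[(a)] $\ov{c(j)}=a_j$ for $j\ge1$, and $\ov{c(j)}=0$ for $j\le0$;
\item[(b)] as $j$ ranges over $J_n$, the element $c(j)$ ranges over the $n$-th direct factor $A_n$.
\end{itemize}
Indeed, an element of $J_n$ is congruent to $0$ modulo $m_i$ for $i<n$, and is not congruent modulo $m_i$ to any element of $\{1,\dots,i\}\cup J_i$ for $i>n$. Define $c'(j)=(c'_n(j))_n\in\prod_nB_n$ in the same way, starting from $B$.

Let $\zeta=e^{\pi i/3}$ and $\mathcal O=\Z[\zeta]=\Z\oplus\Z\zeta$. Thus $\zeta$ has order $6$ and $1-\zeta$ is a unit of $\mathcal O$. Put
\[
Q=\mathcal O\times\mathcal O,\qquad Q_n=Q/m_nQ,\qquad H_n=L_n\wr Q_n,\qquad H=\prod_nH_n.
\]
Let $\varphi$ be the automorphism of $H_n$, and hence of $H$, induced by $\alpha$ on $L_n$ and multiplication by $\zeta$ on $Q_n$. It is fixed-point-free by Lemma~\ref{lem:wreath}. Since $m_n\to\infty$, the group $Q$ embeds diagonally in $H$. Define $f_n\colon Q_n\to A_n$ and $h_n\colon Q_n\to B_n$ by
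\[
f_n(k+j\zeta,\,0)=p_k(\theta)c_n(j),\qquad h_n(0,\,k+j\zeta)=p_k(\theta)c'_n(j),
\]
all other values being trivial. These are well defined because $d_n\mid m_n$. Put $f=(f_n)_n$ and $h=(h_n)_n$.

Let $M_A\le H$ be generated by the $Q$-conjugates of all $\varphi^i(f)$, $i\in\Z$, and define $M_B$ likewise from $h$. These subgroups are invariant and normalized by $Q$. They are abelian, since they lie in $\prod_nA_n^{Q_n}$ and $\prod_nB_n^{Q_n}$. Set
\[
N=\langle M_A,M_B\rangle,\qquad G=N\rtimes Q\le H.
\]
Then $G$ is invariant under $\varphi$ and is residually finite.

\smallskip\noindent\emph{Step 2: $G$ is finitely generated, and $R(\varphi,M_A)=R(\varphi,M_B)=1$.}
On the $\Z[Q]$-module $\prod_nA_n^{Q_n}$, the automorphism $\varphi^6$ acts by applying $\beta$ to all values, and commutes with $Q$. Let $\tau\in\Z[Q]$ be the sum of the translations by $(1,0)$ and $(-1,0)$. The recurrence for the $p_k$ gives $\tau f=\theta f$. By \eqref{eq:theta},
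\begin{equation}\label{eq:cubic}
(\beta-1)\beta(\tau-\beta)f=f,\qquad\text{that is,}\qquad\bigl(\beta^3-(\tau+1)\beta^2+\tau\beta+1\bigr)f=0.
\end{equation}
The leading and constant coefficients equal $1$, so every $\beta^if$, $i\in\Z$, lies in the $\Z[Q]$-span of $f,\beta f,\beta^2f$. Applying $\varphi^0,\dots,\varphi^5$, we see that the elements $\varphi^i(f)$ with $0\le i<18$ generate $M_A$ as a $\Z[Q]$-module.

The subgroup $(\varphi^6-1)M_A$ is invariant under $Q$ and $\varphi$, and it contains $f$ by \eqref{eq:cubic}. It therefore equals $M_A$. Hence $\varphi-1$ is onto on $M_A$, that is, $R(\varphi,M_A)=1$. The same arguments apply to $M_B$, using the translations by $(0,\pm1)$. In particular, $G$ is finitely generated.

\smallskip\noindent\emph{Step 3: the derived subgroup $N'$.}
For $q\in Q$, let $\varepsilon_q\colon\prod_nL_n^{Q_n}\to\prod_nL_n$ be evaluation at $q$. For $x\in\prod_nL_n$, let $\iota_q(x)$ be the sequence of functions whose $n$-th term has value $x_n$ at the image of $q$ and is trivial elsewhere. The map $\iota_q$ induces an embedding $L_\infty\to H_\infty$, denoted by the same symbol. Distinct points of $Q$ have distinct images in $Q_n$ for large $n$. So the subgroups $\iota_q(K)$ generate their restricted direct product
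\[
\mathcal K=\bigoplus_{q\in Q}\iota_q(K)\le H_\infty.
\]
We claim that $\ov{N'}=\mathcal K$ and $\iota_0(\Delta)\le N'$.

By (a) and the inclusion $\theta(A)\le A$, we have $\ov{\varepsilon_q(f)}\in A$ for all $q\in Q$. Since $A$ is invariant, $\ov{\varepsilon_q(M_A)}\le A$, and similarly $\ov{\varepsilon_q(M_B)}\le B$. As $\langle A,B\rangle$ normalizes $K$, it follows that $\ov N$ normalizes $\mathcal K$.

Let $f'$ be a $Q$-conjugate of some $\varphi^i(f)$, and let $h'$ be a $Q$-conjugate of some $\varphi^{i'}(h)$. There are $u,v\in\mathcal O$ such that, for every $n$, the function $f'_n$ is supported on the image of $\mathcal O\times\{v\}$ and $h'_n$ is supported on the image of $\{u\}\times\mathcal O$. These two subsets of $Q_n$ meet only in the image of $q=(u,v)$. Hence
\begin{equation}\label{eq:cross}
[f',h']=\iota_q\bigl([\varepsilon_q(f'),\varepsilon_q(h')]\bigr).
\end{equation}
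These commutators normally generate $N'$ in $N$, so $\ov{N'}\le\mathcal K$.

Conversely, let $q\in Q$ and $j,j'\in\Z$. Translate $f$ so that the point $(j\zeta,0)$ moves to $q$, and translate $h$ so that $(0,j'\zeta)$ moves to $q$. Then \eqref{eq:cross} gives
\begin{equation}\label{eq:values}
\iota_q\bigl([c(j),c'(j')]\bigr)\in N'.
\end{equation}
By (a), this proves that $\ov{N'}=\mathcal K$. By (b), it also shows that $N'$ contains $\iota_0\bigl(\bigoplus_n[A_n,B_n]\bigr)$.

Now let $\delta\in\Delta$. By (a) and Lemma~\ref{lem:two}(4), there is a product $w$ of elements $[c(j),c'(j')]^{\pm1}$ with $\ov w=\ov\delta$. Both $w$ and $\delta$ lie in $\prod_n[A_n,B_n]$, so $\delta w^{-1}\in\bigoplus_n[A_n,B_n]$. Together with \eqref{eq:values}, this gives $\iota_0(\delta)\in N'$. The claim is proved, and $\Delta$ embeds in $G$.

\smallskip\noindent\emph{Step 4: $R(\varphi,G)=1$.}
Put $D=N'\cap\bigoplus_nH_n$, and consider the invariant normal series
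\[
1\le D\le N'\le N\le G.
\]
By Lemma~\ref{lem:one}(2), it suffices to show that $\varphi$ has Reidemeister number $1$ on each factor.
\begin{itemize}
\item For $D$ this follows from Lemma~\ref{lem:one}(1).
\item On $N'/D\cong\mathcal K$ we have $\varphi(\iota_q(x))=\iota_{\zeta q}(\alpha(x))$. The orbits of $\zeta$ on $Q$ have length $1$ or $6$, so Lemmas~\ref{lem:two}(3) and~\ref{lem:one}(3) apply.
\item The group $N/N'$ is an equivariant quotient of $M_A\times M_B$, so Step~2 applies.
\item On $G/N\cong Q$, multiplication by $1-\zeta$ is onto.
\end{itemize}
This completes the proof of (1).

\smallskip\noindent\emph{Step 5: finite extensions.}
Let $\Delta$ be virtually residually finite solvable, and let $\Delta_0$ be a residually finite solvable normal subgroup of finite index $d$. Put $F=\Delta/\Delta_0$, and take $G\ge\Delta_0$ and $\varphi$ as in (1). Then $\Delta$ embeds in $\Delta_0\wr F$, and hence in $G^d\wr F$, which is finitely generated and residually finite. Let $\psi$ be the automorphism of $G^d\wr F$ induced by the identity of $F$ and the automorphism
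\[
(g_1,\dots,g_d)\longmapsto(\varphi(g_d),g_1,\dots,g_{d-1})
\]
of $G^d$. For $t\in F$, the automorphism $\conj_t\circ\psi$ permutes the $d^2$ copies of $G$ in the base group in cycles of length $d$, and its $d$-th power acts as $\varphi$ on each copy. By Lemma~\ref{lem:one}(3), every element $b$ of the base group has the form $xt\psi(x)^{-1}t^{-1}$. Thus $bt$ is $\psi$-twisted conjugate to $t$, and $R(\psi)\le d$.
\end{proof}

\section{Open questions}

\subsection{Finitely presented groups}
The construction in Section~\ref{sec:embedding} gives no control over presentations, so the following case of the conjecture is not decided by Corollary~\ref{cor:counterexample}.

\begin{quest}
Is every finitely presented residually finite group without property $R_\infty$ virtually solvable?
\end{quest}

\subsection{Automorphisms of finite order}
Each application of Lemma~\ref{lem:four} brings a new prime into the order of $\alpha$. Consequently, the orders of the automorphisms of the finite groups $H_n$ are unbounded.

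\begin{quest}
Let $G$ be a finitely generated residually finite group with an automorphism $\varphi$ of finite order such that $R(\varphi)<\infty$. Must $G$ be virtually solvable, or at least amenable?
\end{quest}

\end{document}
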